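# The homogenization length of the planar random conductance model at strong disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random conductance model on $\mathbb Z^2$ with independent conductances $a=e^{\beta X}$, for instance log-normal ones, when the disorder $\beta$ is large. Let $\xi$ be the correlation length of bond percolation at distance $1/\beta$ from criticality. We prove matching upper and lower bounds on the spatial averages and on the growth of correctors, in units of $\xi$ and with constants independent of $\beta$. We deduce that the homogenized coefficient is asymptotic to the median of $a$, and that a square sample has this conductance if and only if it is much larger than $\xi$. This confirms, in the plane, the critical path analysis of Ambegaokar–Halperin–Langer and Shklovskii–Efros.

MSC-class: 35B27, 35R60, 60K35, 82B43

## 1. Introduction

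This article determines how the size of correctors depends on the degeneracy of the conductances, for a classical family of planar networks. We first describe the question and the answer predicted in physics. We then state our results and compare them with earlier work.

### 1.1. Length scales in degenerate homogenization

Given random conductances on $\mathbb Z^d$, the corrector $\phi$ is the function that makes $x_1+\phi$ harmonic. Under weak dependence, the average of $\nabla\phi$ over a box of radius $R$ should be of order $\mathcal C_RR^{-d/2}$, with $\mathcal C_R$ bounded. Gloria and Qi [GQ] prove this when $a$ and $a^{-1}$ have high moments, and they single out the optimal constants in their bound as the main remaining problem. In dimension two, $\mathcal C_R$ is a length: averages of $\nabla\phi$ become small once $R$ exceeds it. To find its size is thus to find the scale at which a degenerate medium starts to homogenize.

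The table lists bounds on this scale. Here $\Gamma$ is a moment norm of $a+a^{-1}$, and $\Theta$ is the ellipticity contrast.

| Setting | Length | Reference |
|---|---|---|
| i.i.d., finite moments | at most $C\Gamma^{C_0}$, with $C,C_0$ depending on the law | [GQ] |
| finite range of dependence | at most $\exp(C\log^2\Theta)$ | [AK] |
| finite range of dependence | at most $\Theta^{C}$ | [AKL] |
| i.i.d., $a=e^{\beta X}$, $d=2$ | of order $\xi$, between two powers of $\beta$ | Theorem 1 |

For $a=e^{\beta X}$, the first three bounds are at least exponential in $\beta$. Physics predicts a much smaller scale. According to critical path analysis [AHL], conduction is governed by the value $a_c$ at which the edges with $a\ge a_c$ start to percolate. Much stronger edges act as wires, and much weaker edges are absent. The edges comparable to $a_c$ have density of order $1/\beta$. The medium should therefore become homogeneous at the correlation length of percolation with parameter $p_c+1/\beta$ [SE, Ch. 5]. In the plane, the homogenized coefficient should be $a_c$ itself; see [TH, LD]. We prove both statements.

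### 1.2. Assumptions and main results

Let $(X_e)$ be i.i.d. variables on the edges of $\mathbb Z^2$, whose distribution function $F$ satisfies

$$F(0)=\tfrac12,\qquad F'(0)\text{ exists and is positive},\qquad \mathbb E[e^{t|X|}]<\infty\ \text{ for all }t. \tag{H}$$

For $\beta\ge1$ we set $a_e=e^{\beta X_e}$, so that the median $a_c$ equals $1$. Gaussian $X$ gives log-normal conductances.

Let $A(x)$ be the diagonal matrix of the conductances of the edges $\{x,x+e_i\}$. The gradient $\nabla\phi$ minimizes $\mathbb E[(e_1+\nabla\varphi)\cdot A(e_1+\nabla\varphi)]$ in the closure, for this energy, of the gradients of bounded stationary fields $\varphi$. The minimum is the homogenized coefficient $\bar a$. The function $u=x_1+\phi$ is harmonic, and its current has mean $\bar ae_1$.

Let $e^*$ be the dual edge obtained by turning an oriented edge $e$ counterclockwise by a right angle. The conjugate function $u^*$ and the flux corrector $\sigma$ are defined by

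$$\nabla_{e^*}u^*=a_e\nabla_eu,\qquad u^*=\bar a\,x_2+\sigma .$$

We evaluate dual functions at $x\in\mathbb Z^2$ through the dual vertex $x+(\frac12,\frac12)$. Set

$$\Phi=(\phi,\sigma),\qquad \mathcal C_R=R\,\big|\langle\nabla\Phi\rangle_{B_R}\big|,$$

where $\langle\cdot\rangle_{B_R}$ is the average over $[-R,R]^2$.

For critical bond percolation, let $\pi(r,R)$ be the probability that four arms, alternately open and dual, cross the annulus $B_R\setminus B_r$. It equals $1$ by convention if $r\ge R$. With $\pi(n)=\pi(1,n)$, define

$$\xi=\xi(\beta):=\min\{n\ge1:\ n^2\pi(n)\ge\beta\}.$$

By Kesten's scaling relation [K], for large $\beta$ this is comparable to the correlation length at parameter $\frac12+\frac1\beta$. One has $c\beta^{1+\varepsilon}\le\xi\le C\beta^{1/\varepsilon}$ for some $\varepsilon>0$. The four-arm exponent $\frac54$, established on the triangular lattice in [SW], corresponds to $\xi=\beta^{4/3+o(1)}$. We do not use its value.

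**Theorem 1.** *Assume (H). There are positive constants $c,C,C_q,K,\beta_0$, independent of $\beta$, with the following properties.*

(i) *For all $\beta\ge1$ we have $c\le\bar a\le C$. Moreover, for all $q<\infty$, $R\ge1$ and $x\in\mathbb Z^2$,*
$$\|\mathcal C_R\|_q\le C_q\,\xi,\qquad \Big\|\max_{y\in B_\xi(x)}|\Phi(y)-\Phi(0)|\Big\|_q\le C_q\,\xi\,\log^{\frac12}\Big(2+\frac{|x|}\xi\Big).$$

(ii) *For all $\beta\ge\beta_0$ and $R,|x|\ge K\xi$,*
$$\|\mathcal C_R\|_2\ge c\,\xi,\qquad \|\Phi(x)-\Phi(0)\|_2\ge c\,\xi\,\log^{\frac12}\Big(\frac{|x|}\xi\Big).$$

The estimates are thus sharp jointly in the spatial scale and in the disorder. For log-normal conductances, $\log\Gamma$ is of order $\beta^2$, so the optimal dependence on $\Gamma$ is polylogarithmic.

For a rectangle $Q$, let $\mathcal G(Q)$ be the effective conductance between its left and right sides.

**Theorem 2.** *Assume (H), and let $\beta\to\infty$.*

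(i) *The homogenized coefficient $\bar a$ converges to $a_c=1$.*

(ii) *For any integers $L=L(\beta)\ge1$, the conductance $\mathcal G([0,L]^2)$ converges to $1$ in probability if and only if $L/\xi\to\infty$.*

If $X$ is symmetric, then $\bar a=1$ by duality [Dy]. Part (i) shows that symmetry is asymptotically irrelevant.

### 1.3. Comparison to the literature and general strategy of the proof

For a fixed law, optimal corrector bounds go back to [GO, GNO] in the uniformly elliptic case. Degenerate laws are treated in [AN, CGQ, GQ], and percolation clusters in [Da]. These works do not determine how the constants depend on the law. The upper bounds of [AK, AKL] apply in every dimension and to far more general fields than ours. In high dimension, [GHL] finds the order of the conductivity of near-critical Bernoulli percolation. For critical path analysis, the earlier rigorous results known to us identify $\log\bar a$ to leading order; see [GK].

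We are not aware of an earlier two-sided bound on correctors in such a regime. Our proof is planar, and (H) excludes laws with an atom at the median, such as binary mixtures.

The argument has four steps.

1. At scale $\xi$, we construct circuits of bounded resistance and dual circuits of bounded conductance. These bounds hold in every $L^q$, uniformly in $\beta$, because the four-arm exponent is strictly larger than one. Weak edges on a path are counted through near-critical four-arm events, as in work on invasion and first-passage percolation [DSV, DLW].
2. The circuits replace ellipticity and yield a Meyers estimate for oscillations at scale $\xi$.
3. We resample blocks of size $\xi$ and close the estimates by buckling. Steps 2 and 3 adapt the scheme of [GO, CGQ, GQ]. The new point is that the effect of a block is expressed on a dual circuit around it, so that no individual conductance enters.
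4. For the lower bound, we show that one block creates a dipole of order one. We then apply Bessel's inequality, as in [W], to the homogenization commutator of [DGO].

### 1.4. Notation

- $|x|$ is the sup norm, $B_r(z)=z+[-r,r]^2$ and $B_r=B_r(0)$.
- $\|\cdot\|_q$ is the norm of $L^q(\mathbb P)$, and $\langle f\rangle_D$ is the average of $f$ over $\mathbb Z^2\cap D$.
- $\nabla_ev$ is the difference of $v$ along $e$. We write $\mathcal E(v;D)=\sum_{e\subset D}a_e|\nabla_ev|^2$ and $\operatorname{osc}(v;D)=\sup_Dv-\inf_Dv$.
- The resistance of a path is the sum of $a_e^{-1}$ along it. We set $Y_e=\log a_e$.
- Constants $c,C$ may depend on the law of $X$ and on moment exponents, but never on $\beta$.
- $\mathcal K$ is a nonnegative random variable with $\|\mathcal K\|_q\le C_q$ for all $q$. It may change from line to line and depend on the squares involved, but not on the functions being estimated.

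## 2. Structure of the proof

### 2.1. Circuits at the correlation length

Consider an open annulus $\{n<|x-x'|<2n\}$ with arbitrary center $x'\in\mathbb R^2$. Let $\mathcal R_n$ be the least resistance of a circuit in this annulus that surrounds its hole.

**Proposition 1.** (i) *If $10\xi\le n\le80\xi$, then $\|\mathcal R_n\|_q\le C_q$ for all $q$.*

(ii) *For all $\eta>0$ and $M\ge1$ there are $c,\beta_0>0$ such that $\mathbb P(\mathcal R_n\le\eta)\ge c$ whenever $\beta\ge\beta_0$ and $10\le n\le M\xi$.*

The dual network, with conductances $a_e^{-1}$, corresponds to $-X$, which also satisfies (H). Hence Proposition 1 applies to it too.

### 2.2. Large-scale regularity

In the rest of this section and in Sections 4–6, we assume that $X$ is bounded. The constants will not depend on the bound, and Appendix A.2 removes this assumption. All moments of $\nabla\phi$ are then finite [GO, GNO]. By uniqueness of correctors, $u^*/\bar a$ is the analogue of $u$ for the dual network, and comparing energies gives

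$$\bar a(X)\,\bar a(-X)=1. \tag{2.1}$$

Set $N=80\xi$. We rescale the lattice to $\mathbb L=N^{-1}\mathbb Z^2$ and divide $u,u^*,\phi,\sigma$ by $N$. The mean energy of $u$ per unit area is still $\bar a$.

For $z\in\mathbb Z^2$, let $\gamma_z$ and $\gamma_z^*$ be the optimal circuit and the optimal dual circuit in $\{1<|x-z|<2\}$. Define

$$\kappa_z=1+\sum_{e\in\gamma_z}a_e^{-1}+\sum_{e^*\in\gamma_z^*}a_e,\qquad \omega_z(v)=\operatorname{osc}(v;B_2(z)).$$

The field $\kappa$ is stationary and finitely dependent, and its moments are bounded uniformly in $\beta$. The circuits $\gamma^*_z$ and $\gamma^*_{z'}$ of nearest neighbors $z,z'$ intersect, since their interiors overlap and they cannot be nested.

If $v$ is harmonic in $B_2(z)$, or is a truncation of such a function, the maximum principle and Cauchy–Schwarz along $\gamma_z$ give

$$\operatorname{osc}(v;B_1(z))^2\le\kappa_z\,\mathcal E(v;B_2(z)). \tag{2.2}$$

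In particular $1=\mathbb E[u(e_1)-u(0)]\le C\bar a^{1/2}$. With (2.1), this proves $c\le\bar a\le C$.

For $x,y\in\mathbb L$, let $v_{xy}$ be the finite-energy function, unique up to a constant, such that

$$\sum_ea_e\nabla_ev_{xy}\nabla_eh=h(x)-h(y)\qquad\text{for all $h$ of finite energy.} \tag{2.3}$$

**Proposition 2.** *There is $p>2$, independent of $\beta$, such that the following holds with $\alpha=1-\frac2p$, for all $z\in\mathbb Z^2$ and $r\ge100$. If $v$ is harmonic in $B_r(z)$ and $1\le s\le r$, then*

$$\langle\omega(v)^p\rangle_{B_{r/40}(z)}^{1/p}\le\mathcal K\,r^{-1}\operatorname{osc}(v;B_r(z)), \tag{2.4}$$
$$\operatorname{osc}(v;B_s(z))\le\mathcal K\,(s/r)^\alpha\operatorname{osc}(v;B_r(z)). \tag{2.5}$$

*If $x,y\notin B_r(z)$ and $1\le s\le r/4$, then, with $\mathcal K$ independent of $x,y$,*

$$\operatorname{osc}(v_{xy};B_s(z))\le\mathcal K\,(s/r)^\alpha . \tag{2.6}$$

### 2.3. Sensitivity, buckling, and lower bounds

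**Proposition 3.** *For all $q<\infty$ and $x,y\in\mathbb L$,*
$$\|\omega_0(u)\|_q\le C_q,\qquad \|\phi(x)-\phi(y)\|_q\le C_q\log^{\frac12}(2+|x-y|).$$
*If $I$ is a segment of $\mathbb L$ of length $\ell$, and $h\in\mathbb L$ satisfies $|h|\le\ell+1$, then the average of $\phi(x+h)-\phi(x)$ over $x\in I$ is bounded by $C_q$ in $L^q$.*

By duality, the same bounds hold for $(u^*,\sigma)$. The sum of $\nabla_i\phi$ over a square telescopes to a sum of differences between two opposite sides. Theorem 1(i) therefore follows by scaling back. Theorem 1(ii) follows in the same way from the next result.

**Proposition 4.** *Let $G_R=N^{-1}\sum_{x\in\mathbb L\cap B_R}(\bar a\nabla_1\phi-\nabla_2\sigma)(x)$. If $\beta\ge\beta_0$ and $R,|x|\ge K$, then*
$$\|G_R\|_2\ge cR,\qquad \|\Phi(x)-\Phi(0)\|_2^2\ge c\log|x|.$$

## 3. Proof of Proposition 1

This section takes place on the unscaled lattice, and $X$ need not be bounded.

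### 3.1. Input from percolation

There is $\varepsilon>0$ such that, for $1\le r\le s\le R$,

$$\pi(r,R)\asymp\pi(r,s)\,\pi(s,R),\qquad c\,(r/R)^{2-\varepsilon}\le\pi(r,R)\le C\,(r/R)^{1+\varepsilon}. \tag{3.1}$$

See [K], [GPS1, §2.2], and Garban's appendix to [SS] for the last inequality.

For $1\le t\le\beta$, set $\ell_t=\min\{n\ge1:n^2\pi(n)\ge\beta/t\}$. Then $\ell_1=\xi$, $\ell_\beta=1$ and $\ell_t^2\pi(\ell_t)\asymp\beta/t$. By (3.1),

$$c\,(t'/t)^{1+\varepsilon}\le\ell_t/\ell_{t'}\le C\,(t'/t)^{1/\varepsilon}\qquad(1\le t\le t'\le\beta). \tag{3.2}$$

By (H), we can fix $x_0\in(0,1)$ such that

$$cx\le\mathbb P(0<\pm X<x)\le\mathbb P(0<\pm X\le x)\le\min(Cx,\tfrac14)\qquad(0<x\le x_0). \tag{3.3}$$

For $1\le t\le x_0\beta$, the correlation lengths of the configurations $\{Y\ge\pm t\}$ are thus comparable to $\ell_t$, by Kesten's relation. We use this in the following standard form [K, N], for lengthwise crossings of a $4n\times\frac n4$ rectangle.

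- **(K1)** For every $\eta>0$ there is $K$ such that, if $n\ge K\ell_t$, a crossing with $Y\ge-t$ exists with probability at least $1-\eta$.
- **(K2)** For every $K$ there is $c>0$ such that, if $n\le K\ell_t$, a crossing with $Y\ge t$ exists with probability at least $c$.

Call a percolation configuration *$k$-admissible* if all edges with $Y>k$ are open and all edges with $Y<-k$ are closed. Call an edge $e$ *$k$-important* if $|Y_e|\le k$ and some $k$-admissible configuration has four alternating arms around $e$ up to distance $c_1\ell_k$. Here $c_1\in(0,1)$ is a small constant.

**Lemma 1.** *For $1\le k\le x_0\beta$, a given edge is $k$-important with probability at most $C\ell_k^{-2}$.*

This is a version of near-critical stability [K, DSV, GPS2]. A proof is included in Appendix A.1.

### 3.2. Removing weak edges from a path

A crossing of a rectangle is a simple path in it from the left side to the right side. Given a rectangle $Q$ and an integer $m$, let $Q^\leftrightarrow$ be $Q$ extended by $m$ to the left and right. Let $Q^\updownarrow$ be $Q$ extended by $m$ upward and downward.

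**Lemma 2.** *There is an integer $K_0$ with the following property. Let $1\le t\le x_0\beta$ and $n\ge m:=K_0\ell_t$, and let $Q$ have sides at most $n$. There is a random variable $Z\geq0$ with $\mathbb E[Z]\le C(n/\ell_t)^2$ such that every crossing $\gamma$ of $Q^\leftrightarrow$ with $Y\ge-t$ can be replaced by a crossing $\gamma'$ of $Q^\updownarrow$ satisfying:*

(a) *every edge of $\gamma'$ with $Y_e\le t$ belongs to $\gamma$;*

(b) *$\sum_{e\in\gamma',\,Y_e\ge s}a_e^{-1}\le e^{-s}Z$ for every $s\le t$.*

*Proof.* Let $k_j=2^jt$, and let $J\ge0$ be the largest index with $k_J\le x_0\beta$. Starting from $Q_0=Q^\leftrightarrow$, define $Q_j$ by extending $Q_{j-1}$ upward and downward by $2\ell_{k_j}$. By (3.2), the total extension is at most $m$ if $K_0$ is large.

For $1\le j\le J$, let $Z_j$ be the number of $k_j$-important edges in $Q_J$. Let $Z_{J+1}$ be the number of all edges in $Q_J$. Since $\ell_{k_J}\le C$, Lemma 1 and (3.2) give

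$$\mathbb E[Z_j]\le C\,2^{2j/\varepsilon}(n/\ell_t)^2\qquad(1\le j\le J+1).$$

Hence $Z=\sum_{j=1}^{J+1}e^{1-2^{j-1}}Z_j$ has the required mean.

We construct crossings $\gamma^j$ of $Q_j$, starting from $\gamma^0=\gamma$. At stage $j$, open the edges of $Q_j$ with $Y>k_j$, and the edges of $\gamma^{j-1}$ with $Y\le k_j$. Close all other edges. Next examine the open edges with $Y\le k_j$ one at a time, and close each of them if an open crossing survives. Let $\gamma^j$ be an open crossing in the resulting configuration.

All open edges have $Y\ge-t$, so this configuration is $k_j$-admissible in $Q_j$. Every remaining open edge with $Y\le k_j$ is pivotal for the crossing and lies in $Q_{j-1}$. If it also lies in the vertical strip spanned by $Q$, it is at distance at least $2\ell_{k_j}$ from $\partial Q_j$. It is then $k_j$-important. Thus $\gamma^j$ has at most $Z_j$ edges with $Y\le k_j$ in that strip, and later stages add no such edge.

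Let $\gamma'$ be a subpath of $\gamma^J$ that crosses the strip. Only edges with $Y>t$ were ever added, which gives (a). The sum in (b) is at most

$$e^{-s}Z_1+\sum_{j=2}^{J+1}e^{-k_{j-1}}Z_j\le e^{-s}Z,$$

since $s\le t$ and $t\ge1$. ∎

### 3.3. Conclusion

Let $m=K\ell_t$, with $K>4K_0$ a multiple of $4$. Apply Lemma 2 to the rectangle $[-\frac74m,\frac74m]\times[\frac54m,\frac32m]$ and its three rotations. The four resulting crossings contain a circuit in $\{m<|x|<2m\}$. By (a), they satisfy $Y\ge s$ if the original ones do, for $|s|\le t$.

We combine this with Markov's inequality for $Z$, first with (K1) and $s=-t$, then with (K2), Harris' inequality and $s=t$. For every $\eta>0$ we obtain $K,K',c_0>0$ such that

$$\mathbb P(\mathcal R_m\le K'e^{t})\ge1-\eta,\qquad \mathbb P(\mathcal R_m\le K'e^{-t})\ge c_0\qquad(1\le t\le x_0\beta). \tag{3.4}$$

Now center such an annulus at each point of $m\mathbb Z^2$. Circuits of neighboring points intersect. If $m\le n/100$, a nearest-neighbor circuit of points in the middle third of the annulus of size $n$ therefore yields a circuit in that annulus. Its resistance is at most the sum of the resistances of the small circuits.

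*Proof of (i).* The claim is trivial for bounded $\beta$, so let $\beta$ be large. Call a point of $m\mathbb Z^2$ good if its annulus has a circuit of resistance at most $K'e^t$. These events are finitely dependent. For $\eta$ small, a Peierls argument gives a circuit of good points outside an event of probability $Ce^{-cn/m}$. By (3.2), $ct^{1+\varepsilon}\le n/m\le Ct^{1/\varepsilon}$. Therefore

$$\mathbb P(\mathcal R_n>Ce^{2t})\le Ce^{-ct^{1+\varepsilon}}\qquad(1\le t\le x_0\beta), \tag{3.5}$$

where bounded values of $t$ are absorbed in the constant.

To treat larger values of $\mathcal R_n$, note that the annulus contains at least $n/2$ disjoint rectangular circuits. The resistance $S$ of each satisfies $\mathbb E[S^{1/\beta}]\le Cn$, by subadditivity of $x\mapsto x^{1/\beta}$. By independence,

$$\mathbb P(\mathcal R_n>\lambda)\le(Cn\lambda^{-1/\beta})^{n/2}.$$

Since $n/\beta\to\infty$, this gives $\|\mathcal R_n\|_{2q}\le C(Cn)^\beta\le e^{C\beta\log\beta}$ for $\beta$ large. By Cauchy–Schwarz and (3.5), the event $\{\mathcal R_n>Ce^{2x_0\beta}\}$ contributes at most $C\exp(Cq\beta\log\beta-c\beta^{1+\varepsilon})\le C_q$ to $\mathbb E[\mathcal R_n^q]$. The remaining contribution is bounded by (3.5).

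*Proof of (ii).* Fix a large $t_1$. Let $t$ be the smallest number of the form $2^jt_1\le x_0\beta$ for which $m=K\ell_t\le n/100$. By (3.2), $n/m\le CMt_1^{1/\varepsilon}$. The second bound in (3.4) and Harris' inequality give

$$\mathbb P\big(\mathcal R_n\le C(n/m)e^{-t_1}\big)\ge c_0^{\,Cn/m}.$$

This proves the claim for $t_1$ large enough. If no such $t$ exists and $\beta$ is large, then $n\le C$. In that case it suffices to require $X\ge x_0$ along one fixed circuit. ∎

## 4. Proof of Proposition 2

Write $o_z=\operatorname{osc}(v;B_1(z))$ and $\mu_z=o_z^2/\kappa_z$. Note that $\omega_z(v)\le\sum_{|z'-z|\le1}o_{z'}$. Unless stated otherwise, squares are centered at the origin.

### 4.1. Poincaré and Caccioppoli estimates

Let $r\ge2$ be an integer, and let $v$ be harmonic in $B_{3r}$, or a truncation of such a function. By the maximum principle, $\operatorname{osc}(v;B_r)\le\sum_{|z|=s}o_z$ for every integer $s\in[r,2r]$. Averaging over $s$ and using (2.2), we get

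$$\operatorname{osc}(v;B_r)\le Cr\langle o\rangle_{B_{2r}}\le C\langle\kappa\rangle_{B_{2r}}^{1/2}\,\mathcal E(v;B_{3r})^{1/2}. \tag{4.1}$$

Next let $r\ge4$ be an integer and let $v$ be harmonic in $B_{4r}$. We build a cutoff that varies only across the dual circuits. Let $D_z$ be the set of vertices enclosed by $\gamma_z^*$, so that $B_1(z)\cap\mathbb L\subset D_z\subset B_2(z)$. Take $\bar\chi:\mathbb Z^2\to[0,1]$ equal to $1$ on $B_{r+2}$, zero outside $B_{2r}$, and $\frac2r$-Lipschitz. Put

$$\chi(x)=\max\{\bar\chi(z):x\in D_z\}.$$

Then $|\nabla_e\chi|\le C/r$. Moreover $\nabla_e\chi=0$ unless $e^*\in\gamma_z^*$ for some $z\in B_{3r}$. Testing the equation with $\chi^2(v-\lambda)$ and using (2.2), we obtain for every $\lambda\in\mathbb R$

$$\langle\mu\rangle_{B_r}\le Cr^{-2}\,\mathcal E(v;B_{r+2})\le Cr^{-2}\big\langle\kappa_z\,(|v(z)-\lambda|+\omega_z(v))^2\big\rangle_{z\in B_{3r}}. \tag{4.2}$$

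Choose $\lambda=\langle v\rangle_{B_{3r}}$. We use the Sobolev inequality on $\mathbb Z^2$ for $v-\lambda$, and the embedding $\ell^{4/3}\subset\ell^4$ for $\omega$:

$$\big\langle(|v(z)-\lambda|+\omega_z(v))^4\big\rangle_{B_{3r}}^{1/4}\le Cr\,\langle o^{4/3}\rangle_{B_{4r}}^{3/4}.$$

Since $o^{4/3}=\kappa^{2/3}\mu^{2/3}$, two applications of Hölder's inequality turn (4.2) into

$$\langle\mu\rangle_{B_r}\le C\,\langle\kappa^6\rangle_{B_{4r}}^{1/3}\,\langle\mu^{3/4}\rangle_{B_{4r}}^{4/3}. \tag{4.3}$$

### 4.2. Gehring's lemma above a random scale

Let $r_\diamond(z)\ge4$ be the least integer such that $\langle\kappa^6\rangle_{B_r(z)}\le2\mathbb E[\kappa^6]$ for all integers $r\ge r_\diamond(z)$. By Rosenthal's inequality for finitely dependent sums, all moments of $r_\diamond$ are bounded. For $x\in\mathbb R^2$, set

$$\rho(x)=\min_z\big(r_\diamond(z)+\tfrac1{100}|x-z|\big).$$

This function is $\frac1{100}$-Lipschitz, and $4\le\rho(z)\le r_\diamond(z)$. We have $\langle\kappa^6\rangle_{B_r(x)}\le C$ for all $r\ge\rho(x)$.

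Extend $\mu$ to $\mathbb R^2$ as a constant on each unit square centered at an integer point. Among the dyadic squares built on these unit squares, take the maximal ones whose side is at most the infimum of $\rho$ on them. They partition the plane. On each of them, $\rho$ lies between the side and three times the side. Let $f$ be the function that equals, on each of these squares, the mean of $\mu$ over it.

We claim that, if $v$ is harmonic in $B_{20r}(x)$ with $r>0$, then

$$\frac1{r^2}\int_{B_r(x)}f\le C\Big(\frac1{r^2}\int_{B_{20r}(x)}f^{3/4}\Big)^{4/3}. \tag{4.4}$$

If $r\le\rho(x)$, every square of the partition that meets $B_r(x)$ has side at least $r/4$. It thus covers a fixed fraction of $B_{2r}(x)$, and (4.4) follows. If $r>\rho(x)$, every square of the partition that meets $B_{17r}(x)$ has side at most $1.2r$. In this case we apply (4.3) with radius $\lceil3r\rceil$, at the integer point nearest to $x$. Jensen's inequality on each square of the partition then gives (4.4).

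We now use Gehring's lemma in the local form of [GM]. If (4.4) holds whenever $B_{20r}(x)$ lies in a square $Q$, then the $L^s$-mean of $f$ on $\frac12Q$ is at most $C$ times its mean on $Q$. The constants $s>1$ and $C$ depend only on the constant in (4.4).

Let $r\ge\rho(0)$ be an integer and let $v$ be harmonic in $B_{20r}$. Taking $Q=B_{3r}$, and then (4.2) with $\lambda=v(0)$, we find

$$\langle f^s\rangle_{B_r}^{1/s}\le C\langle\mu\rangle_{B_{5r}}\le Cr^{-2}\operatorname{osc}(v;B_{20r})^2 .$$

Fix $2<p<2s$. Since $o_z^2\le\kappa_z\rho(z)^2f(z)$, Hölder's inequality gives

$$\langle o^p\rangle_{B_r}^{1/p}\le\mathcal K\,r^{-1}\operatorname{osc}(v;B_{20r}). \tag{4.5}$$

For $r<\rho(0)$, this bound holds trivially with $\mathcal K=\rho(0)$. This proves (2.4). Estimate (2.5) is trivial for $s\ge r/100$. For smaller $s$, it follows from the first inequality in (4.1), Hölder's inequality and (4.5).

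### 4.3. Dipoles

Let $r\ge2$ be an integer and let $x,y\notin B_{3r}$. Let $\tilde v$ be $v_{xy}$ truncated at its minimum and its maximum over $B_r$, and let $\delta$ be the difference of these two values. By (2.3),

$$\mathcal E(\tilde v;\mathbb L)\le\sum_ea_e\nabla_ev_{xy}\nabla_e\tilde v=\tilde v(x)-\tilde v(y)\le\delta .$$

Now (4.1) gives $\delta^2\le C\langle\kappa\rangle_{B_{2r}}\delta$, that is, $\operatorname{osc}(v_{xy};B_r)\le C\langle\kappa\rangle_{B_{2r}}$. Together with (2.5), this proves (2.6). ∎

## 5. Proof of Proposition 3

### 5.1. The effect of one block

Let $E_z$ be the set of edges whose midpoint lies in $z+[-\frac12,\frac12)^2$. Suppose that $a'$ differs from $a$ only on $E_z$, and that both fields have laws absolutely continuous with respect to $\mathbb P$. Let $u'$ be associated with $a'$, and set $w=u-u'$.

The function $w$ has finite energy. Indeed, the correctors with a massive term satisfy $\|\nabla(\phi_T-\phi_T')\|_{\ell^2}\le C_a\|e_1+\nabla\phi'_T\|_{\ell^2(E_z)}$, with $C_a$ depending on the ellipticity only, and Fatou's lemma applies as $T\to\infty$. Finitely supported functions are dense for the energy seminorm. Hence, for all $h$ of finite energy,

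$$\sum_ea_e\nabla_ew\nabla_eh=-\sum_{e\in E_z}(a_e-a'_e)\nabla_eu'\nabla_eh. \tag{5.1}$$

**Lemma 3.** *Let $W_z=\omega_z(u)+\omega_z(u')$. Then $\operatorname{osc}(w;\mathbb L)\le W_z$. If $x,y\notin B_2(z)$, then*

$$|w(x)-w(y)|\le2\kappa_z\,W_z\,\omega_z(v_{xy}). \tag{5.2}$$

*Proof.* Testing (5.1) with $(w-\max_{B_1(z)}w)_+$ shows that $w$ attains its supremum in $B_1(z)$. The same holds for the infimum, which gives the first claim.

For (5.2), normalize $w$ and $v=v_{xy}$ to vanish at $z$. Test (2.3) with $w\mathbf 1_{D_z^c}$, test (5.1) with $v\mathbf 1_{D_z^c}$, and subtract. Only the edges $e$ leaving $D_z$ remain. If $e^+$ denotes the outer endpoint of $e$, we obtain

$$w(x)-w(y)=\sum_{e^*\in\gamma_z^*}a_e\big(w(e^+)\nabla_ev-v(e^+)\nabla_ew\big).$$

The conductances in this sum add up to at most $\kappa_z$. ∎

### 5.2. Control of increments by the local oscillation

Let $w_z$ be the difference $w$ obtained by resampling $E_z$ independently. We use the moment form of the Efron–Stein inequality [BBLM]. If $q\ge2$ and $G^z$ is the observable $G$ after resampling $E_z$, then

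$$\|G-\mathbb EG\|_q\le C_q\Big\|\Big(\sum_z|G-G^z|^2\Big)^{1/2}\Big\|_q. \tag{5.3}$$

Define $p_*$ by $\frac1p+\frac1{p_*}=\frac12$. Fix $q\ge\max(p_*,16/\alpha)$, and put

$$\theta=\alpha/4,\qquad \Omega=\|\omega_0(u)\|_{q(1+\theta)}<\infty .$$

Given $x,y\in\mathbb L$, let $L=2+|x-y|$ and $d(z)=\min(|z-x|,|z-y|)$. For dyadic $r\ge2^{10}$, set

$$S_r^2=\sum_{z:\ r\le d(z)<2r}|w_z(x)-w_z(y)|^2 .$$

We define $S_{2^9}$ in the same way, with the sum over $d(z)<2^{10}$. We claim that

$$\|S_r\|_q\le C\,\Omega\,\min\{1,(L/r)^\alpha\}. \tag{5.4}$$

For $r=2^9$, this follows from the first assertion of Lemma 3. For larger $r$, cover the range of summation by a bounded number of squares $B=B_{r/200}(z')$ with $d(z')\ge r$. By (2.6), $\operatorname{osc}(v_{xy};B_{r/5}(z'))\le\mathcal K$.

If $r\ge8L$, this bound improves. For $x',y'\in B_{r/5}(z')$, equation (2.3) gives the reciprocity relation

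$$v_{xy}(x')-v_{xy}(y')=v_{x'y'}(x)-v_{x'y'}(y).$$

By (2.6), applied around the integer point nearest to $x$, the right-hand side is at most $\mathcal K(L/r)^\alpha$ in absolute value.

In both cases, (5.2), Hölder's inequality and (2.4) yield

$$\Big(\sum_{z\in B}|w_z(x)-w_z(y)|^2\Big)^{1/2}\le Cr\,\langle(\kappa W)^{p_*}\rangle_B^{1/p_*}\langle\omega(v_{xy})^p\rangle_B^{1/p}\le\mathcal K\min\{1,(L/r)^\alpha\}\,\langle(\kappa W)^{p_*}\rangle_B^{1/p_*}.$$

The resampled field has the same law as $a$. Minkowski's and Hölder's inequalities therefore bound the last factor by $C\Omega$ in $L^{q(1+\theta/2)}$. This proves (5.4).

Summing the squares over $r$ in (5.3), we obtain

$$\|\phi(x)-\phi(y)\|_q\le C\,\Omega\,\log^{\frac12}L. \tag{5.5}$$

Now let $G$ be the average over $x\in I$ of $\phi(x+h)-\phi(x)$. Split $G-G^z$ according to the dyadic size $r$ of $d(z)$, taken with $y=x+h$. For given $z$, the fraction of $x\in I$ with $d(z)<2r$ is at most $C\min(1,r/L)$. By Cauchy–Schwarz, the $\ell^2$-norm in $z$ of the piece of index $r$ is at most $C\min(1,r/L)^{1/2}$ times the quadratic mean of $S_r$ over $x\in I$. Thus

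$$\|G\|_q\le C\,\Omega\sum_{r\text{ dyadic}}\min\{(r/L)^{1/2},(L/r)^\alpha\}\le C\,\Omega. \tag{5.6}$$

### 5.3. Buckling

It remains to show $\Omega\le C$. For an integer $r\ge100$, we have $\operatorname{osc}(u;B_r)\le2r+T_r$, where

$$T_r=2\max_{z\in B_r\cap\mathbb Z^2}\big(|\phi(z)-\phi(0)|+\omega_z(u)\big).$$

By (5.5),
$$\|T_r\|_q\le C\,\Omega\,r^{2/q}\log^{1/2}r\le C\,\Omega\,r^{\alpha/4}.$$

By (2.5), $\omega_0(u)\le\mathcal Kr^{-\alpha}(2r+T_r)$. The right-hand side is at most $3r$ if $\mathcal K\le r^{\alpha/4}$ and $T_r\le r^{1+3\alpha/4}$. Hence, for every $m$,

$$\mathbb P(\omega_0(u)>3r)\le C_mr^{-m}+C\,\Omega^q\,r^{-q(1+\alpha/2)}.$$

Since $\theta<\alpha/2$, integration gives $\Omega^{q(1+\theta)}\le C+C\Omega^q$. As $\Omega$ is finite, $\Omega\le C$. ∎

## 6. Proof of Proposition 4

### 6.1. A block that raises the energy

Let $\mathcal A$ be the increasing event that $\{\frac14<|x|<\frac12\}$ contains a surrounding circuit $\gamma$ of resistance at most $\eta$. The small constant $\eta$ is fixed below. This event depends only on $E_0$. By Proposition 1(ii), $\mathbb P(\mathcal A)\ge c(\eta)$ for large $\beta$.

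By Harris' inequality and Strassen's theorem, we can couple $a\sim\mathbb P(\,\cdot\mid\mathcal A)$ and $a'\sim\mathbb P$ so that $a\ge a'$, with equality outside $E_0$. All previous moment bounds hold for $a$, with constants depending on $\eta$. Set

$$w=u-u',\qquad w^*=u^*-(u')^*,\qquad \Delta=\sum_{e\in E_0}(a_e-a'_e)\nabla_eu\nabla_eu'.$$

Let $\mathcal E'$ be the energy for $a'$. Exchanging $a$ and $a'$ in (5.1) and testing with $w$ gives

$$\Delta=\mathcal E'(w;\mathbb L)+\sum_{e\in E_0}(a_e-a'_e)|\nabla_eu|^2 .$$

Both terms are nonnegative. In particular, $\mathcal E(u;B_1)\le2\Delta+2\mathcal E'(u';B_1)$.

Let $\gamma'$ be the optimal circuit for $a'$ in $\{\frac18<|x|<\frac14\}$, and let $\mathcal R'$ be its resistance. The maximum principle for $u'$ and for $u$ yields

$$|u'(\tfrac18e_1)-u'(0)|\le\operatorname{osc}(w;\gamma')+\operatorname{osc}(u;\gamma)\le(\mathcal R'\Delta)^{1/2}+\big(2\eta\Delta+2\eta\,\mathcal E'(u';B_1)\big)^{1/2}.$$

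The left-hand side has mean at least $\frac18$. Since $a'\sim\mathbb P$, the means of $\mathcal R'$ and $\mathcal E'(u';B_1)$ are bounded independently of $\eta$. Fixing $\eta$ small, we conclude that

$$\mathbb E[\Delta]\ge c. \tag{6.1}$$

### 6.2. The dipole seen from far away

By (5.2) and (2.6), and then by (2.4), we have for large $r$

$$\operatorname{osc}(w;\mathbb L\setminus B_r)\le\mathcal Kr^{-\alpha},\qquad \langle\omega(w)^2\rangle_{B_{2r}\setminus B_{r/3}}^{1/2}\le\mathcal Kr^{-1-\alpha}. \tag{6.2}$$

Outside $E_0$ we have $\nabla_{e^*}w^*=a_e\nabla_ew$, and $w^*$ is harmonic for the dual network. For $|z|>3$ it follows that

$$\text{the oscillation of $w^*$ on and inside $\gamma_z^*$ is at most }\kappa_z\,\omega_z(w). \tag{6.3}$$

For an oriented edge $e=(x,y)$, let $\bar w_e$ and $\bar u_e$ be the means of the values at its endpoints. Outside $E_0$, consider the current

$$J_e=a_e\big(w(x)u(y)-u(x)w(y)\big)=\bar w_e\nabla_{e^*}u^*-\bar u_e\nabla_{e^*}w^*.$$

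It is divergence-free outside $B_1$. By Green's formula for $u$ and $u'$, its flux out of $B_1$ is

$$\sum_{e\subset B_1}(a'_e-a_e)\nabla_eu\nabla_eu'=-\Delta .$$

Hence $J$ sums to $-\Delta$ along any closed dual walk that winds once counterclockwise around $B_1$.

Let $r$ be a large integer and let $y\in\mathbb Z^2\cap B_{r/2}$. List the integer points $z_i$ of $\partial B_r(y)$ counterclockwise. For a pair of functions $(g,g^*)$, define

$$\Lambda_{r,y}(g,g^*)=\sum_i\Big(\bar a\,g(z_i)\,(z_{i+1}-z_i)_2+g^*(z_i)\,(z_{i+1}-z_i)_1\Big).$$

Choose $b_i\in\gamma^*_{z_{i-1}}\cap\gamma^*_{z_i}$, and walk from $b_i$ to $b_{i+1}$ along $\gamma^*_{z_i}$. On this arc, replace $\bar w_e$ by $w(z_i)$ and $\bar u_e$ by $u(z_i)$. The error is at most $2\kappa_{z_i}\omega_{z_i}(u)\omega_{z_i}(w)$. Up to the sum of these errors, $-\Delta$ equals

$$\sum_iw(z_i)\big(u^*(b_{i+1})-u^*(b_i)\big)-\sum_iu(z_i)\big(w^*(b_{i+1})-w^*(b_i)\big).$$

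By Proposition 3, up to additive constants that cancel in these sums, $u^*(b_i)-\bar a(z_i)_2$ and $u(z_i)-(z_i)_1$ are bounded by $\mathcal K_{z_i}\log^{1/2}r$.

In the first sum, summation by parts makes this remainder multiply $w(z_i)-w(z_{i-1})$. In the second sum, it multiplies an increment controlled by (6.3). The main part of the second term is

$$-\sum_i(z_i)_1\big(w^*(b_{i+1})-w^*(b_i)\big)=\sum_iw^*(b_{i+1})(z_{i+1}-z_i)_1,$$

and (6.3) lets us replace $w^*(b_{i+1})$ by $w^*(z_i)$. Altogether,

$$|\Delta+\Lambda_{r,y}(w,w^*)|\le\log^{\frac12}r\,\sum_i\mathcal K_{z_i}\,\omega_{z_i}(w). \tag{6.4}$$

Let $\Lambda_r$ be the average of $\Lambda_{r,y}$ over $y$. A given point belongs to a fraction at most $C/r$ of the contours. By (6.2), the average of the right-hand side of (6.4) therefore has expectation at most $Cr^{-\alpha}\log^{1/2}r$.

Set
$$\Psi(x)=\mathbb E[\Phi(x)-\Phi(0)\mid\mathcal A].$$
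Up to a constant, this is the expectation of $(w,w^*)(x)$. Since $\Lambda_r$ annihilates constants, (6.1) gives

$$|\Lambda_r\Psi|\ge c\qquad\text{for all }r\ge r_0. \tag{6.5}$$

### 6.3. Conclusion by Bessel's inequality

The translates $\mathcal A_z$ of $\mathcal A$ are independent. Every centered observable $G$ thus satisfies

$$\mathbb E[G^2]\ge\mathbb P(\mathcal A)\sum_z\mathbb E[G\mid\mathcal A_z]^2 . \tag{6.6}$$

*Averages.* Let $r=\lceil R\rceil$. After telescoping, $G_R$ is a Riemann sum on $\mathbb L$ for $\oint_{\partial B_R}(\bar a\phi\,dx_2+\sigma\,dx_1)$. By stationarity, $\mathbb E[G_R\mid\mathcal A_{-y}]$ is the same sum for $\Psi$ along $\partial B_R(y)$. It differs from $\Lambda_{r,y}\Psi$ by at most

$$C\sum_i\mathbb E\big[\operatorname{osc}((w,w^*);B_3(z_i))\big].$$

By (6.2) and (6.3), the average of this error over $y\in B_{r/2}$ is $O(r^{-\alpha})$. Hence (6.5), (6.6) and Cauchy–Schwarz give $\mathbb E[G_R^2]\ge cr^2$.

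*Growth.* Let $H(z)=\Psi(x+z)-\Psi(z)$. By (6.6),

$$\|\Phi(x)-\Phi(0)\|_2^2\ge c\sum_z|H(z)|^2 .$$

For $r\le|x|/10$, estimates (6.2) and (6.3) give $\operatorname{osc}(\Psi;B_{2r}(x))\le Cr^2|x|^{-\alpha}$. Therefore $|\Lambda_r\Psi(x+\cdot)|\le Cr^3|x|^{-\alpha}$. For $r_0\le r\le c|x|^{\alpha/3}$, it follows from (6.5) that

$$c\le|\Lambda_rH|\le C\Big(\sum_{r/2\le|z|\le3r/2}|H(z)|^2\Big)^{1/2}.$$

These annuli are disjoint when $r$ ranges over the powers of $4$. Summing gives $\sum_z|H(z)|^2\ge c\log|x|$ for large $|x|$. ∎

## 7. Proof of Theorem 2

We return to the unscaled lattice and to general $X$.

### 7.1. Large samples

Let $Q$ have $L_2$ rows of $L_1$ horizontal edges, with $\frac12\le L_1/L_2\le2$. Set $g=\mathcal G(Q)L_1/(\bar aL_2)$. We claim that

$$g\to1\text{ in probability as }L_1/\xi\to\infty,\text{ uniformly in }\beta\ge1. \tag{7.1}$$

Let $\delta$ be the oscillation of $\Phi$ on the $1$-neighborhood of $Q$, divided by $L_1$. Covering $Q$ by squares of side $\xi$, Theorem 1(i) gives

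$$\|\delta\|_4\le C(\xi/L_1)^{1/2}\log^{1/2}(2+L_1/\xi).$$

Let $H$ be the energy of $u$ in $Q$, divided by $\bar aL_1L_2$, where we omit the edges lying on the left and right sides. Then $\mathbb E[H]\le1$.

Truncate $u$ at its maximum on the left side and at its minimum on the right side. For small $\delta$, Dirichlet's principle gives $g\le H(1-C\delta)^{-2}$. By planar duality, $1/\mathcal G(Q)$ is the conductance from top to bottom of the dual rectangle, on which $u^*$ has the same energy as $u$. Thus, for small $\delta$,

$$1\le\max(g,1/g)\le H(1-C\delta)^{-2}.$$

Since $\mathbb E[H]\le1$ and $\delta\to0$ in probability, (7.1) follows.

### 7.2. Only edges near the median matter

Let $Q'$ be a square of side $M\xi$, with $M$ large, and let $1\le s\le t\le x_0\beta$. Let $\mathcal G^{s,t}(Q')$ be its conductance after setting $a_e=\infty$ where $Y_e\ge s$, and $a_e=0$ where $Y_e<-t$. Write $Q'=Q^\leftrightarrow$ as in Lemma 2. Then $Q^\updownarrow$ has aspect ratio $1+O(1/M)$, and we claim that

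$$\frac1{\mathcal G(Q^\updownarrow)}\le\frac1{\mathcal G^{s,t}(Q')}+e^{-s}Z,\qquad \mathbb E[Z]\le CM^2t^{2/\varepsilon}. \tag{7.2}$$

We may assume $\mathcal G^{s,t}(Q')>0$. Take an acyclic optimal unit flow for the modified network. It is the mean flow along a random crossing $\gamma$ with $Y\ge-t$, and its size on $e$ is the probability that $e\in\gamma$.

Replace $\gamma$ by the crossing $\gamma'$ of Lemma 2. By (a), the size of the flow does not increase on edges with $Y<s$. By (b) and Jensen's inequality, the other edges carry energy at most $e^{-s}Z$. Thomson's principle and (3.2) give (7.2).

### 7.3. Proof of (i)

Write $X=F^{-1}(U)$ with $U$ uniform, and set $\tilde X=(U-\frac12)/F'(0)$. This variable is symmetric and satisfies (H). By (2.1), its homogenized coefficient is $1$. We mark the corresponding objects with a tilde.

Fix $k\ge2$. Let $\tilde{\mathcal G}'$ be the conductance of $Q'$ after setting $\tilde a=0$ where $\tilde Y\le-k$, and $\tilde a=\infty$ where $\tilde Y>k$. Apply (7.2) to the dual of $\tilde a$, with $s=t=k$. This gives

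$$\tilde{\mathcal G}(Q'')\le\tilde{\mathcal G}'+e^{-k}\tilde Z,$$

for a rectangle $Q''$ of aspect ratio $1+O(1/M)$.

As $\beta\to\infty$, we have $Y-\tilde Y\to0$ uniformly on $\{|\tilde Y|\le2k\}$, and both variables are nondecreasing in $U$. Comparing the modified conductances edge by edge, we obtain

$$\mathcal G^{k/2,2k}(Q')\ge(1-o(1))\,\tilde{\mathcal G}'.$$

Now apply (7.2) to $a$, with $s=k/2$ and $t=2k$. Let $\beta\to\infty$, then $k\to\infty$, then $M\to\infty$. The errors $e^{-k}\tilde Z$ and $e^{-k/2}Z$ tend to zero in probability. By (7.1), so do $\tilde{\mathcal G}(Q'')-1$ and $\mathcal G(Q^\updownarrow)-\bar a$. Hence $\liminf\bar a\ge1$. The same argument for $-X$, together with (2.1), gives $\limsup\bar a\le1$.

### 7.4. Proof of (ii)

Sufficiency follows from (i) and (7.1). Conversely, suppose that $L\le M\xi$ along a sequence $\beta\to\infty$.

If $L\ge100$, use a row of boundedly many annuli of size $\lfloor L/10\rfloor$, whose circuits intersect successively. By Proposition 1(ii) and Harris' inequality, the square has a crossing of resistance at most $\frac12$ with probability at least $c(M)$. If $L<100$, the same follows by requiring $X\ge x_0$ along one row. In both cases $\mathbb P(\mathcal G([0,L]^2)\ge2)\ge c(M)$, which rules out convergence to $1$. ∎

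## Appendix A. Proof of auxiliary results

### A.1. Near-critical stability: proof of Lemma 1

We follow the argument of [GPS2]. For dyadic $r\le R$, let $b(r,R)$ be the probability that some $k$-admissible configuration has four alternating arms across $B_R\setminus B_r$. We show that

$$b(r,R)\le C_1\pi(r,R)\qquad\text{for }R\le c_1\ell_k .$$

This suffices. Indeed, the arms do not depend on $Y_e$, we have $\mathbb P(|Y_e|\le k)\le Ck/\beta$, and $\pi(c_1\ell_k)\le C\beta/(k\ell_k^2)$.

The bound is trivial for $R\le64r$. Otherwise, take an admissible configuration with four arms. Switch the edges of $B_{R/8}\setminus B_{8r}$, one at a time, to their states in the critical configuration $\{Y>0\}$. If the arms survive, the critical configuration has four arms in this smaller annulus. This has probability at most $C\pi(r,R)$.

If they do not survive, an edge $f$ with $|Y_f|\le k$ is pivotal in some admissible configuration. Let its distance from the origin lie in $[s,2s)$, with $s$ dyadic. One of the arms passes through $f$. Its two halves cannot be joined, by a path of the same type avoiding $f$, within distance $s/4$ of $f$. Otherwise we could reroute the arm between its two neighbors. By duality, there are four alternating arms around $f$ up to distance $s/4$.

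This annulus around $f$ is disjoint from $B_{s/2}\setminus B_r$ and $B_R\setminus B_{4s}$. By independence,

$$b(r,R)\le C\pi(r,R)+C\,\frac k\beta\sum_{4r\le s\le R/8}s^2\,b(1,\tfrac s4)\,b(r,\tfrac s2)\,b(4s,R).$$

We argue by induction on $R$ and, for fixed $R$, by downward induction on $r$. By (3.1), the second term is at most

$$CC_1^3\,\pi(r,R)\,\frac k\beta\sum_{s\le R}s^2\pi(s)\le CC_1^3\,c_1^{\varepsilon}\,\pi(r,R).$$

The induction closes if we first take $C_1$ large and then $c_1$ small. ∎

### A.2. Approximation argument

As in [GQ], we truncate. For $M\ge1$, let $X^M=(X\wedge M)\vee(-M)$. Our constants depend on the law only through (3.3) and the exponential moments, so they are uniform in $M$.

Fix $\beta$. By Theorem 1(i) for $X^M$, the fields $\nabla u^M$ are bounded in every $L^q$, uniformly in $M$. By the ergodic theorem, $\nabla\phi^M$ is the limit in $L^4$ of the gradients of the stationary fields $x\mapsto\phi^M(x)-\langle\phi^M\rangle_{B_n(x)}$. It thus belongs to the closure that defines $\nabla\phi$. Testing both corrector equations with $\nabla(\phi-\phi^M)$ gives

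$$\mathbb E\big[\nabla(u-u^M)\cdot A\nabla(u-u^M)\big]\le\mathbb E\big[|A^{-1/2}(A-A^M)\nabla u^M|^2\big].$$

The right-hand side tends to zero, by Hölder's inequality and dominated convergence. Hence the gradients and the currents converge in $L^1$. So do the increments of $\Phi$, and $\bar a^M\to\bar a$. This extends (2.1) to $X$. The upper bounds of Theorem 1 pass to the limit by Fatou's lemma, and the lower bounds by uniform integrability. ∎
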